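\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[theorem]

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bh}{\mathbf{h}}
\DeclareMathOperator{\ord}{ord}

\title{A CAT(0) square complex with continuum many asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

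\begin{abstract}
An asymptotic cone of a group depends on the choice of an ultrafilter and a sequence of scaling constants. For many non-positively curved groups, including the fundamental groups of compact special cube complexes, this choice is known not to matter. We give an explicit compact non-positively curved square complex, with $78$ squares, whose fundamental group has continuum many asymptotic cones, no two of which are even locally homeomorphic. No set-theoretic hypothesis is used. To our knowledge, this is the first CAT(0) group shown in ZFC to have more than one asymptotic cone, and the first finitely presented group shown in ZFC to have uncountably many. The cones are distinguished by the position of the powers of $5$ relative to the powers of $7$ at the chosen scale. The universal cover of the complex is irreducible, and its Roller boundary equals the Nevo--Sageev boundary.
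\end{abstract}

\maketitle

\section{Introduction}

When a group acts geometrically on a CAT(0) cube complex $X$, a finite amount of combinatorial data determines the geometry of $X$ at infinity, and one expects this geometry to be correspondingly regular. The theory of the Roller boundary, $\partial X$, supports this expectation. Under mild hypotheses, Nevo--Sageev \cite{NS} find a canonical subset $B(X) \subset \partial X$ on which the group acts minimally and which models the Poisson boundary. Levcovitz \cite{Lev} shows that finite configurations of halfspaces decide whether $B(X)$ is all of $\partial X$.

The other standard way to view $X$ from infinity is through its asymptotic cones \cite{Gro, DW}. These are limits of rescaled copies of $X$, and their topology is one of the main sources of quasi-isometry invariants. Unlike a boundary, a cone depends on the choice of an ultrafilter and of scaling constants. Gromov \cite{Gro} asked whether this choice can affect its topology. It cannot for nilpotent groups \cite{Pan} or for hyperbolic groups \cite{DP}. Casals-Ruiz--Hagen--Kazachkov \cite{CHK} prove that it cannot for mapping class groups or for fundamental groups of compact special cube complexes. The last class includes all right-angled Artin groups, and it is natural to ask whether uniqueness holds for every cocompactly cubulated group.

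For general groups, cones need not be unique. Thomas--Velickovic \cite{TV} give a finitely generated group with two non-homeomorphic cones, and Dru\c{t}u--Sapir \cite{DS} give one with continuum many. Neither group is finitely presented. Olshanskii--Sapir \cite{OS} construct a finitely presented group with two cones, one of which is not simply connected, and Osin--Ould Houcine \cite{OO} construct a finitely presented group with infinitely many. The known CAT(0) examples depend on set theory. Kramer--Shelah--Tent--Thomas \cite{KSTT} show that a uniform lattice in $\mathrm{SL}_3(\R)$ has $2^{2^{\aleph_0}}$ cones if the Continuum Hypothesis fails, but only one if it holds.

In this article we show, in ZFC, that uniqueness fails for cubulated groups, already in dimension two. We say two spaces are \textit{locally homeomorphic} if some non-empty open subset of one is homeomorphic to an open subset of the other.

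\begin{introtheorem}[Theorem \ref{thm_main}] \label{intro_thm_main}
There is a compact non-positively curved square complex with $2$ vertices, $28$ edges and $78$ squares whose fundamental group has $2^{\aleph_0}$ asymptotic cones, no two of which are locally homeomorphic.
\end{introtheorem}

This group is torsion-free, CAT(0) and biautomatic \cite{NR}. Its Dehn function is quadratic and all of its cones are contractible. As far as we know, no CAT(0) group was previously known in ZFC to have two non-homeomorphic cones, and no finitely presented group was known in ZFC to have uncountably many. The dimension in Theorem \ref{intro_thm_main} cannot be lowered, since free groups have unique cones. The cardinality cannot be raised in ZFC, since under the Continuum Hypothesis a finitely generated group has at most $2^{\aleph_0}$ cones \cite{KSTT}.

The complex is easy to describe. For a prime $p \ge 5$, let $Y_p$ be the presentation complex of
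\[ \Lambda_p = \big\langle\, a_i, b_i \ (i \in \F_p) ~\big|~ a_i b_{i+j} = b_{i+3j} a_{i+2j} \ (i, j \in \F_p) \,\big\rangle. \]
Given primes $5 \le p < q$, join each of the loops $a_0, b_1, a_2, b_3$ of $Y_p$ to the loop of the same name in $Y_q$ by a cylinder. Call the result $Z_{p,q}$ and its universal cover $X_{p,q}$. The complex in Theorem \ref{intro_thm_main} is $Z_{5,7}$.

The cones are distinguished by a real parameter. Given an ultrafilter $\omega$ and scaling constants $r_n$, let $\Sigma_p$ be the set of finite, positive numbers of the form $\lim_\omega p^{j_n}/r_n$. This is a geometric progression with ratio $p$. The quotients of elements of $\Sigma_p$ by elements of $\Sigma_q$ form a coset of the countable group $p^{\Z}q^{\Z}$ in $\R_{>0}$. We call this coset the \textit{phase} of the corresponding cone of $X_{p,q}$.

\begin{introtheorem}[Theorem \ref{thm_phase}] \label{intro_thm_phase}
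If an asymptotic cone of $X_{p,q}$ is locally homeomorphic to an asymptotic cone of $X_{p',q'}$, then $(p,q) = (p',q')$ and the two cones have the same phase.
\end{introtheorem}

We briefly explain why topology detects the phase. The group $\Lambda_p$ acts by affine maps on the field $\F_p(t)$, and the Frobenius map gives the relation
\[ a_0^P b_1^P = b_3^P a_2^P \]
for every power $P$ of $p$. We show that these are essentially the only large quadrilaterals with sides along the four distinguished generators, even when errors of sublinear size are allowed at the corners (Theorem \ref{thm_approx}). The cylinders make such quadrilaterals topologically visible in a cone. A line along which a cylinder is attached therefore carries two rulers, one measuring the lengths in $\Sigma_p$ and the other those in $\Sigma_q$. A homeomorphism must rescale both rulers by the same factor.

The Roller boundary gives no sign of this behavior. The examples lie in the class for which the theory of \cite{NS, Lev} takes its simplest form.

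\begin{introtheorem}[Theorem \ref{thm_roller}] \label{intro_thm_roller}
The complex $X = X_{p,q}$ is irreducible, has straight links and satisfies $\partial X = B(X)$.
\end{introtheorem}

Several ingredients come from earlier work. The complexes $Y_p$ are complete square complexes in the sense of Wise \cite{Wise_csc}. They are of the kind associated to bireversible automata that generate lamplighter groups \cite{BDR, SS}. Relations between $p$--power powers of generators were found by Bondarenko \cite{Bon} in the quaternionic lattices of Stix--Vdovina, and he uses them to describe the exact relations of the form $a^k b^l c^m d^n = 1$. Shepherd \cite{She} attaches a cylinder to a complete square complex to obtain a cubulation with no factor system. Our estimate for approximate relations adapts the proof of the Mason--Stothers theorem \cite{Mas}. The recognition of vertex spaces in a cone by their separation properties follows the strategy of Kapovich--Leeb \cite{KL}.

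The article is organized as follows. Section \ref{sec_background} reviews square complexes and asymptotic cones. In Section \ref{sec_affine} we study $Y_p$ and prove the relation above, and in Section \ref{sec_approx} we prove its approximate converse. Section \ref{sec_blocks} shows that local homeomorphisms between cones of $X_{p,q}$ respect the decomposition into copies of the universal covers of $Y_p$ and $Y_q$. The rulers are constructed in Section \ref{sec_frames}. The three theorems above are proved in Section \ref{sec_comparing}.

\section{Background} \label{sec_background}

\subsection{Square complexes}

We refer to \cite{Wise_book} for CAT(0) cube complexes and to \cite{Wise_csc} for the facts on square complexes recalled here. We always use the combinatorial metric $d$ on the vertex set, and we identify a subcomplex with its vertex set when speaking of distances.

A square complex is a \textit{VH complex} if each edge is declared horizontal or vertical, and the two kinds alternate around every square. The link of a vertex is then a bipartite graph. The complex is non-positively curved exactly when no link has a double edge, and in that case its universal cover is a CAT(0) square complex. Suppose $Y$ is a connected subcomplex of a non-positively curved square complex $Z$, and each link in $Y$ is a full subgraph of the corresponding link in $Z$. Then the universal cover of $Y$ embeds isometrically in that of $Z$.

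Let $X$ be a CAT(0) VH complex. Two hyperplanes dual to edges of the same kind do not cross. Let $d_h(x,y)$ be the number of hyperplanes that separate $x$ from $y$ and are dual to horizontal edges, and define $d_v(x,y)$ similarly using vertical edges. Then $d = d_h + d_v$, and each of $d_h$ and $d_v$ is the pullback of the metric of a simplicial tree.

A VH complex is \textit{complete} if in every link, each horizontal vertex is joined to each vertical vertex by exactly one edge. The universal cover of a complete VH complex is a product of two trees, with horizontal edges parallel to the first factor.

\subsection{The Roller boundary}

The following notions are used only in Theorem \ref{thm_roller}. The \textit{Roller boundary}, $\partial X$, of a CAT(0) cube complex consists of the ultrafilters on its halfspaces that do not come from vertices. The subset $B(X)$ is the closure of the set of those ultrafilters that have no minimal halfspace. The complex $X$ has \textit{straight links} if for every edge $e$ at a vertex $v$, some edge at $v$ is dual to a hyperplane disjoint from the one dual to $e$.

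\begin{theorem}[{\cite[Corollary 7.3]{Lev}}] \label{thm_lev}
Let $X$ be a cocompact, locally finite CAT(0) cube complex with straight links. If no vertex of $X$ has a link that is a join, then $\partial X = B(X)$.
\end{theorem}

\subsection{Asymptotic cones}

We refer to \cite{DK} for the facts in this subsection. Fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$ and real numbers $r_n \ge 1$ tending to infinity. A statement holds for \textit{almost every} $n$ if it holds on a set in $\omega$. We write $o(r_n)$ for a quantity whose ratio to $r_n$ has $\omega$--limit zero.

Let $X$ be a metric space with base point $v_0$. The \textit{asymptotic cone} $\bX$ of $X$ consists of the sequences $(x_n)$ with $\lim_\omega d(v_0,x_n)/r_n < \infty$. The distance between $(x_n)$ and $(y_n)$ is $\lim_\omega d(x_n,y_n)/r_n$, and sequences at distance zero are identified. A quasi-isometry induces a bi-Lipschitz homeomorphism between cones formed with the same $\omega$ and $(r_n)$. In particular, a group acting geometrically on a CAT(0) square complex has the same cones as that complex, up to homeomorphism.

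Given subsets $A_n \subset X$, their \textit{limit}, $\lim A_n$, is the set of points of $\bX$ represented by a sequence with $x_n \in A_n$. It is closed, and may be empty. Suppose every $A_n$ is isometric to the vertex set of a fixed vertex-transitive graph $A$. Then $\lim A_n$ is either empty or isometric to the cone of $A$. A cone of a simplicial tree is an $\R$--tree, so it contains no simple closed curve.

\begin{definition}[Box]
Let $\bT$ be an asymptotic cone of a regular tree of valence at least three. A \textit{box} is a product of two open balls in $\bT$.
\end{definition}

Boxes are connected, contain simple closed curves, and form a basis for the topology of $\bT \times \bT$. The next lemma implies that a box cannot be separated by a subset of a line.

\begin{lemma} \label{lemma_box}
No non-empty open subset of $\bT$ or of $\bT \times \bT$ is separable. If $C$ is a separable subset of a box $S$, then $S \setminus C$ is connected and dense in $S$.
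\end{lemma}
\begin{proof}
Let $x = (x_n) \in \bT$ and $\epsilon > 0$. For each $n$, choose a rooted binary subtree with root $x_n$. An infinite binary sequence determines a ray in each of these subtrees. Take the vertex at distance $\lfloor \epsilon r_n \rfloor$ along the $n$th ray. This defines a point of $\bT$ at distance $\epsilon$ from $x$. The rays given by two distinct sequences diverge after a number of steps that is independent of $n$, so the two points are $2\epsilon$ apart. Thus every neighborhood of $x$ contains an uncountable discrete set, and the first claim follows.

Write $S = I_1 \times I_2$, and let $C_i$ be the closure in $I_i$ of the projection of $C$. Then $C_i$ is separable, so $I_i \setminus C_i$ is dense in $I_i$. Consider the union of the slices $\{x\} \times I_2$ with $x \notin C_1$ and the slices $I_1 \times \{y\}$ with $y \notin C_2$. It is connected, because each slice of the first kind meets each slice of the second. It is dense in $S$ and disjoint from $C$. The second claim follows.
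\end{proof}

\section{Affine square complexes} \label{sec_affine}

In this section we define the complexes $Y_p$ and find large squares in their universal covers. We fix a prime $p \ge 5$ until the end of Section \ref{sec_approx}. The phrase \textit{power of $p$} includes $p^0 = 1$.

\begin{definition}[The complex $Y_p$] \label{def_Yp}
The VH complex $Y_p$ has one vertex, and oriented horizontal loops $a_i$ and vertical loops $b_i$ for $i \in \F_p$. For each $(i,j) \in \F_p^2$ it has one square, which imposes the relation
\begin{equation} \label{eq_relation}
a_i b_{i+j} = b_{i+3j} a_{i+2j}.
\end{equation}
We set $\Lambda_p = \pi_1 Y_p$. The \textit{special generators} are
\[ c_0 = a_0, \qquad c_1 = b_1, \qquad c_2 = a_2, \qquad c_3 = b_3. \]
\end{definition}

\begin{lemma} \label{lemma_complete}
The complex $Y_p$ is complete. Consequently, its universal cover is the product of two $2p$--regular trees.
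\end{lemma}
\begin{proof}
The four corners of the square \eqref{eq_relation} lie between the pairs of edges
\[ (a_i, b_{i+j}), \qquad (a_{i+2j}, b_{i+j}), \qquad (a_{i+2j}, b_{i+3j}), \qquad (a_i, b_{i+3j}). \]
They realize the four ways to choose an initial or terminal end of each of the two edges. Since $p \neq 3$, in each case the map sending $(i,j)$ to the pair of indices is a bijection of $\F_p^2$. So each end of a horizontal loop and each end of a vertical loop span exactly one corner.
\end{proof}

We next represent $\Lambda_p$ by affine maps of the field $K = \F_p(t)$. Set
\[ \alpha = t, \qquad \beta = \frac{3-t}{1+t}, \]
so that
\begin{equation} \label{eq_curve}
\alpha + \beta + \alpha\beta = 3.
\end{equation}
The function $\alpha$ has a simple zero at $0$ and a simple pole at $\infty$. The function $\beta$ has a simple zero at $3$ and a simple pole at $-1$. Both take the value $1$ at $t = 1$. The five points $0, \infty, 3, -1, 1$ are distinct because $p \ge 5$. The substitution $t \mapsto \beta$ is an automorphism of $K$ which exchanges $\alpha$ and $\beta$.

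For $x \in K^{\times}$ and $z_0 \in K$, let $D(x,z_0)$ be the dilation $z \mapsto z_0 + x(z - z_0)$ with ratio $x$ and center $z_0$. Expanding both terms shows that for every $z \in K$,
\begin{equation} \label{eq_dilations}
\begin{split}
D(x,z_1)D(y,z_2)(z) &- D(y,z_4)D(x,z_3)(z) \\
&= (z_1 - z_4) + (z_2 - z_1)x + (z_4 - z_3)y + (z_3 - z_2)xy.
\end{split}
\end{equation}
When $(z_1,z_2,z_3,z_4) = (i,i+j,i+2j,i+3j)$, the right side equals $j(x + y + xy - 3)$. By \eqref{eq_curve}, the formulas
\[ \rho(a_i) = D(\alpha,i), \qquad \rho(b_i) = D(\beta,i) \]
therefore define a homomorphism $\rho$ from $\Lambda_p$ to the affine group of $K$.

We will not need $\rho$ to be faithful. It does separate certain positive words, and this is enough to lift the relations given by the Frobenius map.

\begin{proposition} \label{prop_frobenius}
For every power $P$ of $p$, the relation $c_0^P c_1^P = c_3^P c_2^P$ holds in $\Lambda_p$.
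\end{proposition}
\begin{proof}
Raising \eqref{eq_curve} to the power $P$ gives $\alpha^P + \beta^P + \alpha^P\beta^P = 3$. So $\rho(c_0^P c_1^P) = \rho(c_3^P c_2^P)$ by \eqref{eq_dilations}.

Any subword $a_u b_v$ can be replaced by one of the form $b_{v'} a_{u'}$ using \eqref{eq_relation}. Hence $c_0^P c_1^P$ is equal in $\Lambda_p$ to a word
\[ w = b_{v_0} \cdots b_{v_{P-1}} a_{u_0} \cdots a_{u_{P-1}}. \]
The word $c_3^P c_2^P$ also has this form, so it suffices to show that $\rho(w)$ determines the indices in $w$. We have
\[ \rho(w)(0) = \sum_{r=0}^{P-1} v_r (1-\beta)\beta^r + \sum_{r=0}^{P-1} u_r (1-\alpha)\alpha^r \beta^P. \]
At $t = 3$, the function $(1-\beta)\beta^r$ vanishes to order exactly $r$, while the second sum vanishes to order at least $P$. So $\rho(w)(0)$ determines $v_0, \dots, v_{P-1}$. It then determines the polynomial $\sum u_r t^r$ as well.
\end{proof}

\section{Approximate squares} \label{sec_approx}

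A quadrilateral in an asymptotic cone only closes up in the group after short words are inserted at its corners. In this section we show that the side lengths in Proposition \ref{prop_frobenius} remain the only possible ones when such errors are allowed.

The \textit{degree} of $f \in K^{\times}$ is its number of poles on the projective line over $\overline{\F}_p$, counted with multiplicity. This is also its number of zeros. We write $\ord_s f$ for the order of vanishing of $f$ at $s$. Note that $|\ord_s f| \le \deg f$ and $\deg(f/g) \le \deg f + \deg g$.

\begin{lemma} \label{lemma_unit_equation}
Let $A_0, A_1, A_2, A_3 \in K^{\times}$ have degree at most $H$. Suppose that
\[ A_0 + A_1\alpha^k + A_2\beta^m + A_3\alpha^k\beta^m = 0 \]
for integers $k$ and $m$ with $|k|, |m| > 2H$. Then there is a power $P$ of $p$ such that both $|k|$ and $|m|$ are within $14H$ of $P$.
\end{lemma}
\begin{proof}
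Dividing the equation by $\alpha^k$ or by $\beta^m$ changes the sign of that exponent and permutes the coefficients. So we may assume $k$ and $m$ are positive. Set
\[ f = -\frac{A_2}{A_0}\beta^m, \qquad \text{so that} \qquad f - 1 = \alpha^k \, \frac{A_1 + A_3\beta^m}{A_0}. \]
As $\beta$ is a unit at $0$ and has a simple zero at $3$, we obtain
\begin{equation} \label{eq_orders}
\ord_0(f-1) \ge k - 2H > 0, \qquad 0 < m - 2H \le \ord_3 f \le m + 2H.
\end{equation}
In particular $f$ is not constant. Let $P$ be the largest power of $p$ for which $f = g^P$ with $g \in K$. Then $g$ is not a $p$th power, so $dg \neq 0$. Since $P$ divides $\ord_3 f$, we have $P \le m + 2H$.

Away from $3$ and $-1$, the functions $f$ and $A_2/A_0$ have the same zeros and poles, with the same multiplicities. These multiplicities are multiples of $P$, and their sum is at most $4H$. Hence $g$ has at most $2 + 4H/P$ distinct zeros and poles. The non-zero differential $dg/g$ has at most simple poles at these points, and has no other poles. A non-zero differential on the projective line has two more poles than zeros. So $dg/g$ has at most $4H/P$ zeros, counted with multiplicity.

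On the other hand, $f - 1 = (g-1)^P$. By \eqref{eq_orders}, $g(0) = 1$ and
\[ \ord_0(dg/g) \ge \ord_0(g-1) - 1 \ge \frac{k-2H}{P} - 1. \]
Comparing the two bounds gives $k \le P + 6H$. We have shown that
\[ k - 6H \le P \le m + 2H. \]
In particular, $k \le m + 8H$. The automorphism of $K$ that exchanges $\alpha$ and $\beta$ preserves degrees, so by symmetry $m \le k + 8H$. It follows that $P \le k + 10H$ and $P \ge m - 14H$, which completes the proof.
\end{proof}

To apply the lemma we must know that none of the four coefficients vanishes. We will see this by evaluating at $t = 1$, where every generator acts trivially.

\begin{theorem} \label{thm_approx}
Let $i_1, i_3 \in \{0,2\}$ and $i_2, i_4 \in \{1,3\}$. Suppose the relation
\[ c_{i_1}^{k_1} w_1 \, c_{i_2}^{k_2} w_2 \, c_{i_3}^{k_3} w_3 \, c_{i_4}^{k_4} w_4 = 1 \]
holds in $\Lambda_p$, where $w_1, \dots, w_4$ are words of total length $\ell$ in the generators and their inverses. If $|k_1|, |k_2| > 16\ell$, then there is a power $P$ of $p$ such that each $|k_s|$ is within $113\ell$ of $P$.
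\end{theorem}
\begin{proof}
The exponent sum in the $a_i$ and the exponent sum in the $b_i$ are homomorphisms $\Lambda_p \to \Z$. Hence
\begin{equation} \label{eq_opposite}
|k_1 + k_3| + |k_2 + k_4| \le \ell.
\end{equation}
Set $k = k_1$ and $m = k_2$. After absorbing $c_{i_3}^{k_1+k_3}$ into $w_3$ and $c_{i_4}^{k_2+k_4}$ into $w_4$, the four exponents become $k, m, -k, -m$, and the $w_s$ have total length at most $2\ell$. Let
\[ u_s = w_1 \cdots w_{s-1}, \qquad g_s = u_s c_{i_s} u_s^{-1}, \qquad u = w_1 w_2 w_3 w_4, \]
where $u_1$ is the empty word. The relation now reads
\[ g_1^k g_2^m = u^{-1} g_4^m g_3^k. \]
Both exponent sums of $u$ are zero, so $\rho(u^{-1})$ is the translation by $\tau = \rho(u^{-1})(0)$. The map $\rho(g_s)$ is a dilation with center $z_s = \rho(u_s)(i_s)$. Its ratio is $\alpha$ for odd $s$ and $\beta$ for even $s$. By \eqref{eq_dilations},
\begin{equation} \label{eq_unit}
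(z_1 - z_4 - \tau) + (z_2 - z_1)\alpha^k + (z_4 - z_3)\beta^m + (z_3 - z_2)\alpha^k\beta^m = 0.
\end{equation}

Let $R_N$ be the $\F_p$--span of the monomials $\alpha^r\beta^s$ with $|r|, |s| \le N$. An element of $R_N$ has poles only at $0, \infty, 3, -1$, each of order at most $N$, so its degree is at most $4N$. If $c$ is a generator or the inverse of one, then $\rho(c)$ maps $R_N$ into $R_{N+1}$. Moreover $\rho(c)(z)$ and $z$ have the same value at $t = 1$, because $\alpha$ and $\beta$ both take the value $1$ there.

It follows that $\tau$ and the $z_s$ lie in $R_{2\ell}$, and that their values at $t = 1$ are $0$ and $i_s$ respectively. So the four coefficients in \eqref{eq_unit} lie in $R_{2\ell}$, and their values at $t = 1$ are
\[ i_1 - i_4, \qquad i_2 - i_1, \qquad i_4 - i_3, \qquad i_3 - i_2. \]
These are non-zero, as $0,1,2,3$ are distinct in $\F_p$. Lemma \ref{lemma_unit_equation} now applies with $H = 8\ell$. It gives a power of $p$ within $112\ell$ of $|k_1|$ and $|k_2|$. The claim for $k_3$ and $k_4$ follows from \eqref{eq_opposite}.
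\end{proof}

\section{Blocks} \label{sec_blocks}

We now glue two of the complexes $Y_p$ together. The goal of this section is Corollary \ref{cor_sheets}, which says that the topology of a cone remembers how the universal cover was assembled.

\begin{definition}[The complex $Z_{p,q}$] \label{def_Z}
Let $5 \le p < q$ be primes. Begin with the disjoint union of $Y_p$ and $Y_q$. For $0 \le i \le 3$, add an edge $e_i$ from the vertex of $Y_p$ to the vertex of $Y_q$. Then add a square along $c_i e_i \bar{c}_i^{\,-1} e_i^{-1}$, where $c_i$ is the special generator of $Y_p$ and $\bar{c}_i$ is that of $Y_q$. The resulting complex is $Z_{p,q}$. We write $X_{p,q}$ for its universal cover and $G_{p,q}$ for its fundamental group.
\end{definition}

Declare $e_i$ to be vertical for even $i$ and horizontal for odd $i$. Then $Z_{p,q}$ is a VH complex. Each of its two links consists of a complete bipartite graph together with four new vertices, the $i$th of which is joined to the two ends of the $i$th special generator. So $Z_{p,q}$ is non-positively curved, and the links in $Y_p$ and $Y_q$ are full subgraphs.

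Let $X = X_{p,q}$. A \textit{block of type $p$} is a component of the preimage of $Y_p$ in $X$, and likewise for $q$. Every vertex lies in exactly one block. A block of type $p$ is an isometrically embedded product of two $2p$--regular trees, and its $1$--skeleton is the Cayley graph of $\Lambda_p$. The \textit{special lines} of this block are the geodesics through the cosets $g\langle c_i \rangle$. They are horizontal for even $i$ and vertical for odd $i$.

Each of the four cylinders in $Z_{p,q}$ lifts to a family of \textit{strips} $\R \times [0,1]$. A strip joins a special line in a block of type $p$ to a special line in a block of type $q$, and every special line bounds exactly one strip. The graph with a vertex for each block and an edge for each strip is the Bass--Serre tree of the evident splitting of $G_{p,q}$. So a strip divides the vertices of $X$ into two \textit{sides}, and any path from one side to the other meets the strip.

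Fix an asymptotic cone $\bX$ of $X$.

\begin{definition}[Limit block]
A \textit{limit block} is a non-empty set $\bM = \lim M_n$, where each $M_n$ is a block. Its \textit{type} is the type of almost every $M_n$. A \textit{special line} of $\bM$ is a non-empty set $\lim L_n$, where $L_n$ is a special line of $M_n$.
\end{definition}

A limit block is isometric to $\bT \times \bT$ with the sum metric, where $\bT$ is a cone of a regular tree. Each of its special lines is isometric to $\R$. It lies in a slice $\bT \times \{y\}$ if almost every $L_n$ is horizontal, and in a slice $\{x\} \times \bT$ otherwise. The limit of a sequence of strips equals the limit of their boundary lines on either side. Hence it is empty or is a special line of two limit blocks.

\begin{lemma} \label{lemma_sides}
Let $E_n$ be a sequence of strips with sides $h_n$ and $h_n^*$, and let $\bE$, $\bh$ and $\bh^*$ be their limits. Then $\bh \cup \bh^* = \bX$ and $\bh \cap \bh^* = \bE$. Any subset of $\bX$ that is homeomorphic to a box is contained in $\bh$ or in $\bh^*$.
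\end{lemma}
\begin{proof}
The first equality is clear. Every vertex of $E_n$ is within distance $1$ of both sides, so $\bE \subset \bh \cap \bh^*$. Conversely, suppose a point is represented both by $x_n \in h_n$ and by $x_n' \in h_n^*$. A geodesic from $x_n$ to $x_n'$ has length $o(r_n)$ and meets $E_n$, so the point lies in $\bE$.

Let $S \subset \bX$ be homeomorphic to a box. The set $S \cap \bE$ is separable, so $S \setminus \bE$ is connected and dense in $S$ by Lemma \ref{lemma_box}. The closed sets $\bh$ and $\bh^*$ partition $S \setminus \bE$. Hence one of them contains $S \setminus \bE$, and therefore contains $S$.
\end{proof}

\begin{lemma} \label{lemma_intersections}
Let $\bM = \lim M_n$ and $\bN = \lim N_n$ be limit blocks, with $M_n \neq N_n$ for almost every $n$. Then $\bM \cap \bN$ is empty or is contained in a special line of $\bM$. Conversely, every special line of $\bM$ is its intersection with a limit block of the other type.
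\end{lemma}
\begin{proof}
Let $E_n$ be the strip adjacent to $M_n$ that has $M_n$ and $N_n$ on opposite sides. By Lemma \ref{lemma_sides}, $\bM \cap \bN \subset \lim E_n$. For the converse, given special lines $L_n \subset M_n$, let $N_n$ be the block across the strip bounded by $L_n$.
\end{proof}

In particular, distinct limit blocks have separable intersection. A limit block is not separable, so it determines the blocks $M_n$ for almost every $n$. Its type and its special lines are thus well defined.

\begin{proposition} \label{prop_box_in_block}
Every subset $S \subset \bX$ that is homeomorphic to a box is contained in a limit block.
\end{proposition}
\begin{proof}
We first find two points of $S$ that do not lie on a common special line. The pseudometrics $d_h$ and $d_v$ induce pseudometrics on $\bX$ whose sum is the metric. We keep the same names for them. One of the two vanishes on any given special line. Suppose that every pair of points of $S$ lies on a special line, so that $d_h$ or $d_v$ vanishes on each pair. Choose distinct points $x, y \in S$, and say $d_h(x,y) > 0 = d_v(x,y)$. Any $z \in S$ satisfies $d_h(z,x) > 0$ or $d_h(z,y) > 0$, and in either case $d_v(z,x) = 0$. So the metric on $S$ is $d_h$, and $S$ embeds in an $\R$--tree. This is impossible, since $S$ contains a simple closed curve.

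Fix points $x = (x_n)$ and $y = (y_n)$ of $S$ that do not lie on a common special line. We next find a limit block containing both. Let $M_n^0, \dots, M_n^{k_n}$ be the blocks along the geodesic in the Bass--Serre tree from the block containing $x_n$ to the block containing $y_n$. Let $E_n^j$ be the strip between $M_n^{j-1}$ and $M_n^j$. The vertices $x_n$ and $y_n$ lie on opposite sides of each of these strips. By Lemma \ref{lemma_sides}, for any choice of one such strip for almost every $n$, the limit of the chosen strips contains $x$ or $y$.

Let $j_n$ be the largest $j \ge 1$ with $d(x_n,E_n^j) \le d(y_n,E_n^j)$, and let $j_n = 0$ if there is none. Set $M_n = M_n^{j_n}$ and $\bM = \lim M_n$. If $j_n = 0$ for almost every $n$, then $x \in \bM$. Otherwise $\lim E_n^{j_n}$ contains $x$ or $y$, and the choice of $j_n$ shows that it contains $x$ in either case. So again $x \in \bM$. Similarly, either $j_n = k_n$ for almost every $n$, or $\lim E_n^{j_n+1}$ contains $y$. Thus $y \in \bM$.

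Finally, suppose that some point $z = (z_n)$ of $S$ is not in $\bM$. For almost every $n$, there is a strip $E_n$ adjacent to $M_n$ whose sides satisfy $z_n \in h_n$ and $M_n \subset h_n^*$. Its limit $\bE$ is contained in $\bM$, so $z \notin \bE$, and hence $z \notin \bh^*$. By Lemma \ref{lemma_sides}, $S \subset \bh$. But then $x$ and $y$ both lie in $\bh \cap \bh^* = \bE$, contrary to their choice.
\end{proof}

Given an open set $U \subset \bX$ and a limit block $\bM$, a \textit{sheet of $\bM$ in $U$} is a connected component of $\bM \cap U$. Sheets are open in $\bM$, since boxes are connected.

\begin{corollary} \label{cor_sheets}
Let $\bX$ and $\bX'$ be asymptotic cones of $X_{p,q}$ and $X_{p',q'}$. Let $f \colon U \to U'$ be a homeomorphism between open subsets of $\bX$ and $\bX'$.
\begin{enumerate}
	\item \label{cor_sheets1} The image of each sheet in $U$ is contained in a unique limit block of $\bX'$.
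	\item \label{cor_sheets2} If two sheets of distinct limit blocks intersect, then their images are contained in distinct limit blocks.
\end{enumerate}
\end{corollary}
\begin{proof}
We use repeatedly that a non-empty open subset of a limit block is not separable, while the intersection of two distinct limit blocks is.

A sheet $V$ is a union of boxes. By Proposition \ref{prop_box_in_block}, the image of each of these lies in a limit block. This limit block is unique, and it is the same for two boxes that overlap. As $V$ is connected, (\ref{cor_sheets1}) follows.

For (\ref{cor_sheets2}), let $V_1$ and $V_2$ be sheets of $\bM_1$ and $\bM_2$ with a common point $y$. Suppose both are mapped into the limit block $\bM'$. Choose a box $S' \subset \bM' \cap U'$ containing $f(y)$. By Proposition \ref{prop_box_in_block}, $f^{-1}(S')$ lies in a limit block $\bN$. For $i = 1,2$, the set $f^{-1}(S') \cap V_i$ is a non-empty open subset of $\bM_i$ contained in $\bN$. Hence $\bM_1 = \bN = \bM_2$.
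\end{proof}

\section{Frames} \label{sec_frames}

In this section we introduce frames, which are the quadrilaterals of Section \ref{sec_approx} as seen in a cone. Their definition refers only to the topology and to the limit blocks, yet their side lengths can be computed exactly.

\begin{definition}[Scale set and phase] \label{def_phase}
Let $\bX$ be the cone of $X_{p,q}$ given by $\omega$ and $(r_n)$. The \textit{scale set} $\Sigma_p$ consists of the finite, positive numbers of the form $\lim_\omega p^{j_n}/r_n$ with $j_n \in \mathbb{N}$. We define $\Sigma_q$ in the same way. The \textit{phase} of $\bX$ is the set $\{ \sigma/\sigma' \mid \sigma \in \Sigma_p, \ \sigma' \in \Sigma_q \}$.
\end{definition}

Choose $j_n$ with $1 \le p^{j_n}/r_n < p$, and let $\lambda = \lim_\omega p^{j_n}/r_n$. Any other sequence of exponents with a finite, positive limit differs from $(j_n)$ by a bounded amount for almost every $n$, and so by a constant for almost every $n$. Every constant can occur, since $j_n \to \infty$. Thus $\Sigma_p = \lambda p^{\Z}$. In particular, $\Sigma_p$ is a discrete subset of $\R_{>0}$, and the phase is a coset of $p^{\Z}q^{\Z}$.

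\begin{definition}[Frame]
A \textit{frame} in a limit block $\bM$ is a simple closed curve in $\bM$ divided into four arcs, called its \textit{sides}, such that each side is also contained in some limit block other than $\bM$.
\end{definition}

By Lemma \ref{lemma_intersections}, an arc in $\bM$ lies in another limit block if and only if it is a segment of a special line of $\bM$. The next proposition is stated for type $p$, and holds equally for type $q$.

\begin{proposition} \label{prop_frames}
Let $\bM$ be a limit block of type $p$.
\begin{enumerate}
	\item \label{prop_frames1} The length of each side of a frame in $\bM$ belongs to $\Sigma_p$.
	\item \label{prop_frames2} Let $J$ be a segment of a special line of $\bM$, of length $\delta \in \Sigma_p$. Then $J$ is a side of a frame in $\bM$ of diameter $2\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\bM = \lim M_n$, and identify the vertex set of each $M_n$ with $\Lambda_p$.

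We first prove (\ref{prop_frames1}). Each side of the frame is a non-degenerate horizontal or vertical segment in $\bM = \bT \times \bT$. We claim that the two kinds alternate. If all four sides were of one kind, the frame would lie in a copy of $\bT$. If three were of one kind, the endpoints of the fourth would agree in both coordinates. If two adjacent sides were horizontal and the other two vertical, the two corners at which the kind changes would agree in both coordinates. None of these is possible for a simple closed curve, so the claim holds.

Number the sides cyclically from $1$ to $4$, beginning with a horizontal one. The $s$th side lies in $\lim L_{s,n}$, where $L_{s,n} \subset M_n$ is a special line labeled by a fixed generator $c_{i_s}$. By the claim, $i_1, i_3 \in \{0,2\}$ and $i_2, i_4 \in \{1,3\}$. Represent the initial and terminal points of the $s$th side by vertices
\[ x_{s,n} \qquad \text{and} \qquad y_{s,n} = x_{s,n} c_{i_s}^{k_{s,n}} \]
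of $L_{s,n}$. The length of this side is $\lim_\omega |k_{s,n}|/r_n > 0$.

The sequences $(y_{s,n})$ and $(x_{s+1,n})$ represent the same point, where indices are taken modulo $4$. As $M_n$ is isometrically embedded, $y_{s,n}^{-1}x_{s+1,n}$ is given by a word $w_{s,n}$ of length $o(r_n)$. Reading around the quadrilateral gives
\[ c_{i_1}^{k_{1,n}} w_{1,n} \, c_{i_2}^{k_{2,n}} w_{2,n} \, c_{i_3}^{k_{3,n}} w_{3,n} \, c_{i_4}^{k_{4,n}} w_{4,n} = 1. \]
Theorem \ref{thm_approx} applies to this relation for almost every $n$. It provides powers $P_n$ of $p$ with $|k_{s,n}| = P_n + o(r_n)$. So every side has length $\lim_\omega P_n/r_n \in \Sigma_p$.

We now prove (\ref{prop_frames2}). Write $\delta = \lim_\omega P_n/r_n$ with each $P_n$ a power of $p$. Then $J = \lim J_n$, where $J_n$ is a segment of length $P_n$ in a special line of $M_n$. By Proposition \ref{prop_frobenius}, the word $c_0^{P_n} c_1^{P_n} c_2^{-P_n} c_3^{-P_n}$ labels a closed path in $M_n$. This path consists of two horizontal and two vertical geodesics in alternation, so it is the boundary of a $P_n \times P_n$ square in the product of trees $M_n$. Its four sides lie on special lines, one with each label. Since $\Lambda_p$ acts transitively on vertices, some translate of this square has $J_n$ as a side. The limit of the boundaries of these translates is the required frame.
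\end{proof}

\section{Comparing the cones} \label{sec_comparing}

We now combine the previous two sections. Frames force a homeomorphism to be affine along special lines, and its slope must be compatible with both scale sets.

\begin{theorem} \label{thm_phase}
Let $\bX$ and $\bX'$ be asymptotic cones of $X_{p,q}$ and $X_{p',q'}$, formed with any ultrafilters and scaling constants. If $\bX$ and $\bX'$ are locally homeomorphic, then $(p,q) = (p',q')$ and the two cones have the same phase.
\end{theorem}
\begin{proof}
Let $f \colon U \to U'$ be a homeomorphism between non-empty open subsets of $\bX$ and $\bX'$. We write $\Sigma$ for the scale sets of $\bX$ and $\Sigma'$ for those of $\bX'$.

Fix $x \in U$. Every vertex of $X_{p,q}$ lies in a strip. So there are limit blocks $\bM_p$ and $\bM_q$, of types $p$ and $q$, whose intersection is a special line through $x$. Choose $\epsilon > 0$ such that $U$ contains the closed ball of radius $3\epsilon$ about $x$. Let $I$ be the segment of this line of radius $\epsilon$ about $x$, and identify $I$ isometrically with $[-\epsilon,\epsilon]$. Let $V_p$ and $V_q$ be the sheets of $\bM_p$ and $\bM_q$ in $U$ that contain $I$.

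By Corollary \ref{cor_sheets}, $f(V_p)$ and $f(V_q)$ lie in distinct limit blocks. By Lemma \ref{lemma_intersections}, the arc $f(I)$ is therefore a segment of a special line. Identifying that line isometrically with $\R$, we may regard $f|_I$ as an increasing, continuous function with $f(0) = 0$.

Let $\bM'$ be the limit block containing $f(V_p)$, and let $p'' \in \{p',q'\}$ be its type. We claim that $f$ takes each frame of $\bM_p$ contained in $V_p$ to a frame in $\bM'$. Indeed, a side of such a frame is a connected subset of $\bN \cap U$ for some limit block $\bN \neq \bM_p$. So it lies in a sheet of $\bN$ that meets $V_p$. By Corollary \ref{cor_sheets}, its image lies in a limit block other than $\bM'$, as required.

Let $\delta \in \Sigma_p$ with $\delta \le \epsilon$, and let $y \in [-\epsilon,\epsilon-\delta]$. By Proposition \ref{prop_frames}(\ref{prop_frames2}), the segment $[y,y+\delta]$ is a side of a frame in $\bM_p$ of diameter $2\delta$. This frame lies in $U$, is connected and meets $I$, so it lies in $V_p$. Applying Proposition \ref{prop_frames}(\ref{prop_frames1}) to its image gives
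\begin{equation} \label{eq_increment}
f(y+\delta) - f(y) \in \Sigma'_{p''}.
\end{equation}
The left side is continuous in $y$, and $\Sigma'_{p''}$ is discrete. So the left side does not depend on $y$, and it equals $f(\delta)$.

It follows that $f(k\delta) = kf(\delta)$ for every integer $k$ with $k\delta \in I$. Applying this to $\delta/p \in \Sigma_p$ gives $f(\delta) = pf(\delta/p)$. Hence the ratio $\mu = f(\delta)/\delta$ is the same for all $\delta \in \Sigma_p$ with $\delta \le \epsilon$. The integer multiples of these numbers are dense in $I$, so $f(y) = \mu y$ for all $y \in I$.

By \eqref{eq_increment}, both $\mu\delta$ and $\mu\delta/p$ belong to $\Sigma'_{p''}$. So $p$ is a power of the prime $p''$. Therefore $p'' = p$ and
\[ \mu\Sigma_p = \Sigma'_p. \]
The same argument applies to $\bM_q$. It shows that $q \in \{p',q'\}$ and that $\mu\Sigma_q = \Sigma'_q$. The constant $\mu$ is the same in both equations, since it is the slope of $f|_I$. Thus $(p,q) = (p',q')$, and $\bX$ and $\bX'$ have the same phase.
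\end{proof}

It remains to check that every phase occurs.

\begin{theorem} \label{thm_main}
For any primes $5 \le p < q$, the group $G_{p,q}$ has $2^{\aleph_0}$ asymptotic cones, no two of which are locally homeomorphic. These can all be taken with scaling constants $r_n = n$. Alternatively, they can all be taken with respect to any one given non-principal ultrafilter. The complex $Z_{5,7}$ has $2$ vertices, $28$ edges and $78$ squares.
\end{theorem}
\begin{proof}
Let $\theta > 0$. Since $\log q/\log p$ is irrational, every point of the circle $\R/(\log p)\Z$ is an accumulation point of the sequence $(l\log q)_{l \ge 1}$. So there are strictly increasing sequences of positive integers $j_n$ and $l_n$ with
\[ p^{j_n}/q^{l_n} \to \theta. \]
Take either any non-principal ultrafilter and $r_n = q^{l_n}$, or $r_n = n$ and a non-principal ultrafilter containing the set $\{q^{l_1}, q^{l_2}, \dots\}$. In both cases $\theta \in \Sigma_p$ and $1 \in \Sigma_q$. So the resulting cone of $X_{p,q}$ has phase $\theta p^{\Z}q^{\Z}$.

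The group $p^{\Z}q^{\Z}$ is countable, so it has $2^{\aleph_0}$ cosets in $\R_{>0}$. By Theorem \ref{thm_phase}, cones with distinct phases are not locally homeomorphic. The cones of $G_{p,q}$ are homeomorphic to the corresponding cones of $X_{p,q}$, and the claims about $G_{p,q}$ follow.

Finally, $Z_{5,7}$ has $10 + 14 + 4$ edges and $25 + 49 + 4$ squares.
\end{proof}

\begin{remark}
We do not know whether two cones of $G_{p,q}$ with the same phase must be homeomorphic. Nor do we know whether $G_{p,q}$ has more than $2^{\aleph_0}$ cones when the Continuum Hypothesis fails.
\end{remark}

Quasi-isometric groups have homeomorphic cones, so Theorem \ref{thm_phase} also gives the following.

\begin{corollary}
The groups $G_{p,q}$ and $G_{p',q'}$ are quasi-isometric only if $(p,q) = (p',q')$.
\end{corollary}

We conclude by returning to the Roller boundary.

\begin{theorem} \label{thm_roller}
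The complex $X = X_{p,q}$ is irreducible, has straight links and satisfies $\partial X = B(X)$.
\end{theorem}
\begin{proof}
Given an edge at a vertex of $X$, there is another edge of the same kind, horizontal or vertical, at that vertex. The hyperplanes dual to these two edges are distinct and do not cross. So $X$ has straight links.

In the link of any vertex, consider the end of the vertical edge $e_0$ and an end of the horizontal edge $a_1$. They are not adjacent and lie in opposite parts of a bipartite graph, so their distance is at least three. A join has diameter at most two. Hence no link is a join. In particular $X$ is not a product, and $\partial X = B(X)$ by Theorem \ref{thm_lev}.
\end{proof}

\end{document}
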